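# Multiplicative Chaos Universality of Orthogonal Polynomial Ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exponential of the counting function of an orthogonal polynomial ensemble on the real line. Throughout the subcritical phase, we show that it is approximated in $L^1$ by the exponential of a smoothed counting function, uniformly over all orthogonality measures and all numbers of particles. Hence a Central Limit Theorem (CLT) for smooth linear statistics with a log-correlated limit always implies convergence to Gaussian multiplicative chaos, whether it holds globally or mesoscopically, in the bulk or at an edge. In particular, convergence of the recurrence coefficients suffices, with no rate and no regularity of the measure. For slowly varying coefficients and a bounded density of particles, we also find the leading order of the maximum of the counting function. In place of Fisher–Hartwig asymptotics, we prove a Szegő-type formula that holds for every ensemble.

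## 1 Introduction

Fix $n\in\mathbb N$ and a positive Borel measure $\mu$ on $\mathbb R$ with moments of all orders and more than $n$ points in its support. The orthogonal polynomial ensemble (OPE) of size $n$ is the random vector $(x_1,\dots,x_n)$ whose law is a constant multiple of
$$\prod_{i<j}(x_i-x_j)^2\,d\mu(x_1)\cdots d\mu(x_n).\tag{1.1}$$
Absolutely continuous measures give the eigenvalues of unitarily invariant random matrices, and lattice measures give sections of random tilings [14]. We allow $\mu=\mu_n$ to vary with $n$. Our object is the centred counting function
$$h_n(x)=\#\{j:x_j\le x\}-\mathbb E\,\#\{j:x_j\le x\}.$$

Consider first the Gaussian Unitary Ensemble (GUE), scaled to $[-1,1]$. By Johansson's CLT [13], $h_n$ converges as a random distribution to the Gaussian field with covariance
$$\Sigma(x,y)=\frac1{2\pi^2}\log\frac{1-xy+\sqrt{1-x^2}\sqrt{1-y^2}}{|x-y|}.\tag{1.2}$$
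The logarithm reflects the fact that all scales between $1/n$ and $1$ contribute equally to $h_n$. A mesoscopic CLT describes one of these contributions. The extreme values of $h_n$ depend on all of them at once, and on their large deviations. They are encoded in the random measures
$$d\xi_n^\gamma(x)=\frac{e^{\gamma h_n(x)}}{\mathbb E e^{\gamma h_n(x)}}\,dx .$$
The Gaussian counterpart of $\xi_n^\gamma$ is Kahane's multiplicative chaos $\xi^\gamma$ [15], which is non-trivial exactly in the subcritical phase $|\gamma|<2\pi$.

For smooth statistics, universality is known in great generality. Breuer and Duits proved the global CLT whenever the recurrence coefficients converge [5], and the mesoscopic CLT in the bulk under a rate of convergence [4]. Liu proved the mesoscopic CLT at hard and soft edges for slowly varying coefficients [23].

Chaos limits, suggested by the work of Fyodorov and Keating [12], are known for much smaller classes. They were proved for Haar unitary matrices in [28, 25, 20], and for analytic one-cut potentials in a part of the subcritical phase in [2]. See [16, 19, 8] for other matrix models. The work closest to ours is that of Claeys, Fahs, Lambert and Webb [9]. For analytic one-cut regular potentials, they proved that $\xi_n^\gamma\to\xi^\gamma$ for all $|\gamma|<2\pi$ and that $\max h_n\sim\pi^{-1}\log n$. Related results on the maximum are in [7, 3, 24]. To our knowledge, all earlier chaos limits for the ensembles (1.1) require an analytic weight and rest on asymptotics of determinants with Fisher–Hartwig singularities.

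We show that no such input is needed: *for OPEs, the CLT implies the chaos limit*. The following two results are special cases of the general theorems in Section 2. They use the recurrence coefficients defined in (2.1).

### Non-varying Weights

**Theorem 1.1.** *Suppose that $a_n\to\frac12$ and $b_n\to0$. Let $|\gamma|<2\pi$, and let $\xi^\gamma$ be the chaos of the field with covariance (1.2). Then, for every bounded Borel function $\phi$ with compact support in $(-1,1)$,*
$$\int\phi\,d\xi_n^\gamma\to\int\phi\,d\xi^\gamma\quad\text{in distribution.}\tag{1.3}$$
*In particular, (1.3) holds if $\mu$ has essential support $[-1,1]$ and $d\mu/dx>0$ almost everywhere on $[-1,1]$.*

### Varying Weights

**Theorem 1.2.** *Suppose that $a_{n+k,n}\to\frac12$ and $b_{n+k,n}\to0$ for every fixed $k\in\mathbb Z$.*

*(a) The convergence (1.3) holds for all $|\gamma|<2\pi$.*

*(b) Suppose also that, for some $c,C>0$,*
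$$|a_{j+1,n}-a_{j,n}|+|b_{j+1,n}-b_{j,n}|\le C/n\qquad\text{for }|j-n|\le cn.\tag{1.4}$$
*Let $I\subset(-1,1)$ be a compact interval of positive length. Assume that the expected number of particles in intervals of length $1/n$ is uniformly bounded in a neighbourhood of $I$. Then*
$$\frac{\max_{I}h_n}{\log n}\to\frac1\pi,\qquad \frac{\min_{I}h_n}{\log n}\to-\frac1\pi\qquad\text{in probability.}\tag{1.5}$$

The hypothesis of part (a) is exactly that of the global CLT in [5]. It allows discrete and singular measures, and it does not require any mesoscopic or microscopic limit to exist. Condition (1.4) is the slow variation used in [23], imposed on a window of length $cn$.

## 2 Statement of Results

### 2.1 Recurrence Relations and Multiplicative Chaos

The orthonormal polynomials of $\mu$ satisfy
$$tp_j(t)=a_{j+1}p_{j+1}(t)+b_jp_j(t)+a_jp_{j-1}(t).\tag{2.1}$$
We write $a_{j,n},b_{j,n}$ when $\mu=\mu_n$. The centred linear statistic of a function $f$ is
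$$X(f)=\sum_j f(x_j)-\mathbb E\sum_j f(x_j).$$

Fix a smooth non-increasing function $g$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put $g_{x,\eta}(t)=g((t-x)/\eta)$ for $\eta>0$, and $g_{x,0}=1_{(-\infty,x]}$. Given $\gamma\in\mathbb R$ and a bounded real Borel function $f$, define
$$h_{n,\eta}(x)=X(g_{x,\eta}+f),\qquad M_\eta(x)=\frac{e^{\gamma h_{n,\eta}(x)}}{\mathbb Ee^{\gamma h_{n,\eta}(x)}}.\tag{2.2}$$
Thus $h_{n,\eta}$ is a mollification of $h_{n,0}$ at scale $\eta$. For $f=0$ we have $h_{n,0}=h_n$. Other choices of $f$ let the count start at a finite point, as is needed at mesoscopic scales.

We call a centred Gaussian field $\mathsf h$ on an open interval $U$ *log-correlated* if its covariance is $\frac1{2\pi^2}\log\frac1{|x-y|}$ plus a continuous function on $U^2$. Let $\mathsf h_\eta$ be its mollification, and let $\phi$ be bounded and Borel with compact support in $U$. For $|\gamma|<2\pi$,
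$$\int\phi\,\frac{e^{\gamma\mathsf h_\eta}}{\mathbb Ee^{\gamma\mathsf h_\eta}}\,dx\to\int\phi\,d\xi^\gamma\quad\text{in }L^1\text{ as }\eta\to0,\tag{2.3}$$
and the random measure $\xi^\gamma$ almost surely charges every interval. For $|\gamma|\ge2\pi$, the left-hand side tends to $0$ in probability. See [1, 15, 26].

### 2.2 Results on Arbitrary Ensembles

Our main theorem has no hypothesis on the ensemble.

**Theorem 2.1.** *Let $|\gamma|<2\pi$. Then*
$$\lim_{\eta\to0}\ \sup\ \mathbb E\left|\int_{-1}^1\phi(x)\big(M_0(x)-M_\eta(x)\big)\,dx\right|=0,$$
*where the supremum is over all $n$, all $\mu$, all bounded $f$, and all Borel $\phi$ with $|\phi|\le1$.*

The range of $\gamma$ is optimal. If the statement held for some $|\gamma|\ge2\pi$, then applying it to the GUE would make the left-hand side of (2.3) Cauchy in $L^1$. This is impossible for $\phi=1_{[-1/2,1/2]}$, since that side has mean $1$ and tends to $0$ in probability.

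An affine image of an OPE is an OPE. Theorem 2.1 can therefore be used at any location and any scale.

**Theorem 2.2.** *Consider any sequence of OPEs, a bounded function $f$, and a log-correlated field $\mathsf h$ on $U$. Suppose that $\int\psi\,h_{n,0}\,dx\to\langle\mathsf h,\psi\rangle$ in distribution for every $\psi\in C_c^\infty(U)$. Then, for all $|\gamma|<2\pi$ and all bounded Borel $\phi$ with compact support in $U$,*
$$\int\phi\,M_0\,dx\to\int\phi\,d\xi^\gamma\quad\text{in distribution.}$$

For example, every mesoscopic edge CLT yields an edge chaos.

**Corollary 2.3.** *Suppose that, after an affine rescaling, $X(F)\to\mathcal N(0,\sigma_F^2)$ for every $F\in C_c^1(\mathbb R)$, where*
$$\sigma_F^2=\frac1{8\pi^2}\iint\left(\frac{F(s^2)-F(t^2)}{s-t}\right)^2ds\,dt .\tag{2.4}$$
*Then the conclusion of Theorem 2.2 holds with $U=(0,\infty)$, $f=-g_{-2,1}$, and covariance*
$$\frac1{2\pi^2}\log\frac{\sqrt x+\sqrt y}{|\sqrt x-\sqrt y|}.$$

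### 2.3 Results on the Maximum

For $\operatorname{Im}z>0$, put
$$W(z)=4(\operatorname{Im}z)^2\;\mathbb E\left|X\!\left(\frac1{\cdot-z}\right)\right|^2.\tag{2.5}$$
We will see that $0<W\le1$ for every OPE. The value $1$ is the mesoscopic limit in the bulk of the GUE.

**Theorem 2.4.** *In the setting of Theorem 2.2, let $I\subset U$ be a compact interval of positive length. Suppose that the following hold uniformly for $x$ in a neighbourhood of $I$:*

*(i) for each $\varepsilon>0$, $W(x+iy)\to1$ as $n\to\infty$, uniformly for $n^{-1+\varepsilon}\le y\le n^{-\varepsilon}$;*

*(ii) the expected number of particles in $[x,x+1/n]$ is bounded.*

*Then (1.5) holds for $h_{n,0}$.*

We do not treat the modulus of the characteristic polynomial, the critical chaos, or the maximum near the edges.

### 2.4 Overview of the Rest of the Paper

Section 3 expresses $W$ through two Weyl functions and gives covariance bounds valid for all OPEs. Section 4 reduces Theorem 2.1 to two propositions, which are proved in Sections 5 and 6. The remaining results are proved in Section 7, and Section 8 gives examples.

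The main difficulty is that an arbitrary OPE need not look Gaussian at small scales. We show that $W^{1/4}$ is superharmonic. It follows that, around a typical point and at all but boundedly many scales, the ensemble either barely fluctuates or resembles an explicit model with one parameter $T\in(0,1]$. The Gaussian case is $T=1$, and it has the largest normalised exponential moments.

## 3 Preliminaries

### 3.1 Some Notations

Let $P$ be the orthogonal projection in $L^2(\mu)$ onto polynomials of degree less than $n$. Let $K$ be its kernel, and put $Q=1-P$. Functions act by multiplication, and $G_z$ is multiplication by $(t-z)^{-1}$. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. Until Section 7, constants never depend on $n$ or $\mu$.

For bounded real functions, the determinantal structure gives
$$\Lambda(f):=\log\mathbb Ee^{X(f)}=\operatorname{Tr}\big(\log(Pe^fP)-PfP\big),\tag{3.1}$$
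with the trace taken on the range of $P$. The covariance of $X(f)$ and $X(f')$ is
$$\operatorname{Cov}(f,f')=\operatorname{Tr}PfQf'P=\frac12\iint(f(t)-f(t'))(f'(t)-f'(t'))K(t,t')^2\,d\mu(t)\,d\mu(t').\tag{3.2}$$

Tilting (1.1) by $e^{X(f)}$ gives the OPE of $e^f\mu$. We denote its covariance by $\operatorname{Cov}_f$. Differentiating $\Lambda$ twice gives
$$\Lambda(\psi)=\int_0^1(1-s)\operatorname{Var}_{s\psi}(\psi)\,ds,\tag{3.3}$$
$$\Lambda(f+e+\psi)-\Lambda(f+e)-\Lambda(f+\psi)+\Lambda(f)=\int_0^1\!\!\int_0^1\operatorname{Cov}_{f+se+s'\psi}(e,\psi)\,ds\,ds'.\tag{3.4}$$

Fix an even smooth function $\chi$, non-increasing in $|t|$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Write $\chi_{x,r}(t)=\chi((t-x)/r)$. For $\psi\in C_c^2(\mathbb R)$, define the affine invariant quantity
$$\|\psi\|_*=(\operatorname{diam}\operatorname{supp}\psi)^2\,\|\psi''\|_\infty .$$

### 3.2 Weyl Functions

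For $z\notin\mathbb R$, let $q_j(z)=\int p_j(t)(t-z)^{-1}d\mu(t)$. Define
$$u(z)=a_n\frac{p_n(z)}{p_{n-1}(z)},\qquad v(z)=a_n\frac{q_n(z)}{q_{n-1}(z)},$$
$$A_z(t)=\frac{a_np_n(t)-u(z)p_{n-1}(t)}{t-z},\qquad B_z(t)=\frac{a_np_n(t)-v(z)p_{n-1}(t)}{t-z}.$$
These are well defined, because $p_{n-1}(z)q_{n-1}(z)=\int p_{n-1}^2(t-z)^{-1}d\mu$ is not real.

**Lemma 3.1.** *We have $PA_z=A_z$, $PB_z=0$, and*
$$\langle A_z,A_w\rangle=\frac{u(z)-\overline{u(w)}}{z-\bar w},\qquad\langle B_z,B_w\rangle=-\frac{v(z)-\overline{v(w)}}{z-\bar w},\tag{3.5}$$
$$[P,G_z]\,\xi=\frac{\langle\xi,B_{\bar z}\rangle A_z-\langle\xi,A_{\bar z}\rangle B_z}{u(z)-v(z)}.\tag{3.6}$$
*If $(c,C_z)$ is either $(u(z),A_z)$ or $(v(z),B_z)$, then*
$$(z-w)G_wC_z=C_z-\frac{(c-v(w))A_w+(u(w)-c)B_w}{u(w)-v(w)}.\tag{3.7}$$
*For $\operatorname{Im}z>0$, we have $\operatorname{Im}u>0>\operatorname{Im}v$ and*
$$W=\frac{4\operatorname{Im}u\,|\operatorname{Im}v|}{|u-v|^2}\in(0,1],\qquad\|[P,G_z]\|_1=\|[P,G_{\bar z}]\|_1=\frac{\sqrt{W(z)}}{\operatorname{Im}z}.\tag{3.8}$$

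*Proof.* The function $A_z$ equals $p_{n-1}$ plus a polynomial of lower degree. If $R$ is a polynomial of degree at most $j$, then $\int Rp_j(t-z)^{-1}d\mu=R(z)q_j(z)$. This gives $PB_z=0$. Next,
$$\int A_z\,(t-w)A_w\,d\mu=-u(w),$$
$$\int B_z\,(t-w)B_w\,d\mu=\int B_z\,a_np_n\,d\mu=\int(t-z)B_zA_z\,d\mu=-v(z).$$
Interchanging $z$ and $w$ and subtracting gives (3.5).

The kernel of $[P,G_z]$ is $(t-t')K(t,t')/((t-z)(t'-z))$, so (3.6) is the Christoffel–Darboux formula. Identity (3.7) is a partial fraction expansion. Finally, (3.5) gives $\|A_z\|^2=\operatorname{Im}u/\operatorname{Im}z$ and $\|B_z\|^2=-\operatorname{Im}v/\operatorname{Im}z$. Since $\mathbb E|X(G_z)|^2=\|QG_zP\|_2^2$, formula (3.8) follows from (3.6). ∎

### 3.3 Covariance Estimates

**Lemma 3.2.** *For bounded $f$ and $\psi$, we have*
$$e^{-\operatorname{osc}f}\operatorname{Var}(\psi)\le\operatorname{Var}_f(\psi)\le e^{\operatorname{osc}f}\operatorname{Var}(\psi),\qquad\operatorname{osc}f=\sup f-\inf f.$$

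*Proof.* Let $\mathcal P$ be the space of polynomials of degree less than $n$. By (3.2), $\operatorname{Var}(\psi)$ is the squared Hilbert–Schmidt norm of the map $R\mapsto\psi R$ from $\mathcal P$ to $L^2(\mu)/\mathcal P$. Passing to $e^f\mu$ multiplies squared norms in both spaces by factors between $e^{\inf f}$ and $e^{\sup f}$. ∎

**Lemma 3.3.** *For $\psi\in C_c^2(\mathbb R)$, we have $\|[P,\psi]\|_1\le C\|\psi\|_*$. Consequently, for bounded $f$ and $f'$,*
$$|\operatorname{Cov}_f(\psi,f')|\le C\|\psi\|_*\|f'\|_\infty,\qquad|\Lambda(f+\psi)-\Lambda(f)|\le C\|\psi\|_*(\|f\|_\infty+\|\psi\|_\infty).\tag{3.9}$$

*Proof.* By affine invariance, assume that the convex hull of the support is $[-1,1]$. Put $\tilde\psi(s+iy)=(\psi(s)+iy\psi'(s))\chi(y)$. Then $|\bar\partial\tilde\psi|\le C\|\psi\|_*|y|$, and the Helffer–Sjöstrand formula reads
$$[P,\psi]=\frac1\pi\int_{\mathbb C}\bar\partial\tilde\psi(z)\,[P,G_z]\,dA(z).\tag{3.10}$$
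The trace norm bound follows from (3.8). Applied to the tilted ensemble in (3.2), it gives the first bound in (3.9). The second then follows from (3.3) and (3.4). ∎

## 4 Proof of Theorem 2.1

We first state two propositions. For $x\in[-1,1]$ and $0\le\eta\le1$, let
$$k_{x,\eta}=g_{x,\eta}-g_{-5,1}.$$
This is a smoothed indicator of $[-5,x]$ with values in $[0,1]$.

We have $g_{x,\eta}+f=k_{x,\eta}+f_1$, where $f_1=f+g_{-5,1}$ does not depend on $x$ or $\eta$. Hence $M_\eta(x)$ is the density of the tilt by $\gamma f_1$, multiplied by the normalised exponential of $\gamma X(k_{x,\eta})$ in the tilted ensemble. The tilted ensemble is again an OPE. We may therefore assume, in Sections 4–6, that
$$M_\eta(x)=\exp\big(\gamma X(k_{x,\eta})-\Lambda(\gamma k_{x,\eta})\big).$$

Define
$$\Phi(s,T)=\frac1{\pi^2}\operatorname{arsinh}^2\!\Big(\sqrt T\sinh\frac s2\Big),\qquad m(x,r)=\int_{|z-x-ir|<r/2}\big|\Delta W^{1/4}\big|\,dA .$$

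**Proposition 4.1.** *For every $s\in\mathbb R$ and $\varepsilon>0$, there is a constant $C$ such that, for every OPE, all $x\in[-1,1]$ and all $0<\eta\le1$,*
$$\left|\Lambda(sk_{x,\eta})-\int_\eta^1\Phi\big(s,W(x+ir)\big)\frac{dr}r\right|\le\varepsilon\log\frac1\eta+C+C\int_\eta^1m(x,r)\frac{dr}r.\tag{4.1}$$
*Moreover, for an absolute constant $C_0$,*
$$\int_{-1}^1\int_0^1m(x,r)\,\frac{dr}r\,dx\le C_0.\tag{4.2}$$

Call $\psi$ *$(x,r)$-regular with constant $B$* if $|\psi|\le B$ on $\mathbb R$, and $\psi$ is $C^2$ on $[x-4r,x+4r]$ with $r|\psi'|\le B$ and $r^2|\psi''|\le B$ there.

**Proposition 4.2.** *Let $x\in[-1,1]$ and $0<r\le1$, and let $\psi$ be $(x,r)$-regular with constant $B$. Put $R_a=\log\mathbb E[M_a(x)e^{X(\psi)}]$.*

*(i) If $0\le a\le r$, then $|R_a-R_r|\le CB$.*

*(ii) If $0<\eta\le r^2/9$, then $|R_0-R_\eta|\le C_B\big(\sqrt\eta/r+\theta_\eta(x)\big)$. Here $\theta_\eta\ge0$ depends only on $\eta$ and the ensemble, and*
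$$\int_{-1}^1\theta_\eta\,dx\le\frac C{\log(1/\eta)}.$$

We now prove Theorem 2.1 by a truncated second moment, following the scheme of Berestycki [1]; see also [20].

### Step 1: Moments at typical points

The function $H(t)=\operatorname{arsinh}(\sqrt T\sinh t)$ satisfies $0\le H'\le1$. For $\tau>1$ and $t\ge0$, this gives
$$H(\tau t)^2-\tau H(t)^2\le\big(H(t)+(\tau-1)t\big)^2-\tau H(t)^2=(\tau-1)\big(\tau t^2-(t-H(t))^2\big).$$
Hence, for all $T\in[0,1]$,
$$\Phi(\tau\gamma,T)-\tau\Phi(\gamma,T)\le\tau(\tau-1)\frac{\gamma^2}{4\pi^2}.\tag{4.3}$$

Since $|\gamma|<2\pi$, we can fix $\tau\in(1,2]$ and $\varepsilon>0$ with $\tau\gamma^2/(4\pi^2)\le1-3\varepsilon$. Put $\kappa=\varepsilon(\tau-1)$. For large $L$, let
$$\mathcal G=\Big\{x\in[-1,1]:\int_0^1m(x,r)\frac{dr}r\le L\Big\}.$$
By (4.2), the complement of $\mathcal G$ in $[-1,1]$ has measure at most $C_0/L$.

We have $\log\mathbb EM_r(x)^\tau=\Lambda(\tau\gamma k_{x,r})-\tau\Lambda(\gamma k_{x,r})$. Apply (4.1) to both terms, with $\kappa/(1+\tau)$ in place of $\varepsilon$. By (4.3),
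$$\mathbb E\big(r^{1-\varepsilon}\big)^{\tau-1}M_r(x)^\tau\le C_L\,r^{\kappa}\qquad(x\in\mathcal G,\ 0<r\le1).\tag{4.4}$$

By splitting $\phi$, we may assume that $0\le\phi\le1$. Since $\mathbb EM_a=1$, we may also assume that $\phi$ vanishes off $\mathcal G$, at the cost of an error $2C_0/L$.

### Step 2: Truncation

Fix a continuous $\omega:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $1-\omega(y)\le y^{\tau-1}$ and $\omega(y)\le2/y$.

Choose scales with $\eta\le\rho\le\delta/16$ and $\delta\le r_0\le1$. In the rest of this section, $r$ runs over the numbers $2^{-j}$. Define
$$\Omega_a(x)=\prod_{a\le r\le r_0}\omega\big(r^{1-\varepsilon}M_r(x)\big),\qquad S_a=\int\phi\,M_a\,\Omega_a\,dx.$$
For $a\le r$, Proposition 4.2(i) gives $\mathbb E[M_a(x)M_r(x)^{\tau-1}]\le C\,\mathbb EM_r(x)^\tau$. By (4.4),
$$\mathbb E\Big|\int\phi M_a\,dx-S_a\Big|\le C_L\,r_0^{\kappa}\qquad(a\in\{0,\eta\}).\tag{4.5}$$

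It remains to bound $\mathbb E(S_0-S_\eta)^2$. We expand it as a double integral over $(x,x')$ and put $d=|x-x'|$.

### Step 3: The region $d<\delta$

The cross term is non-positive here, so we drop it. Let $a\in\{0,\eta\}$, and let $r$ be the smallest dyadic number with $r\ge\max(a,d/16)$.

The function $k_{x',a}$ is $(x,r)$-regular with a fixed constant. Indeed, if $a\ge d/16$, then $r<2a$. Otherwise $r<d/8$, and $[x-4r,x+4r]$ is disjoint from $[x'-a,x'+a]$.

Apply Proposition 4.2(i) with $\psi=\gamma(k_{x',a}-k_{x,r})$. This replaces $M_a(x)$ by $M_r(x)$, and gives
$$\mathbb E[M_a(x)M_a(x')\Omega_a(x)]\le2r^{\varepsilon-1}\,\mathbb E\Big[\frac{M_a(x)M_a(x')}{M_r(x)}\Big]\le Cr^{\varepsilon-1}\,\mathbb EM_a(x')\le Cd^{\varepsilon-1}.$$
So this region contributes at most $C\delta^\varepsilon$.

### Step 4: The region $d\ge\delta$

Let $a,b\in\{0,\eta\}$ and $a\le r<\rho$. We use Proposition 4.2(i) at $x$, then at $x'$, and then (3.9):
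$$\mathbb E[M_a(x)M_b(x')M_r(x)^{\tau-1}]\le C\,\mathbb E[M_{\delta/16}(x')M_r(x)^\tau]\le C_\delta\,\mathbb EM_r(x)^\tau .$$
The same bound holds with the two points interchanged. By (4.4), we may replace $\Omega_a(x)\Omega_b(x')$ by $\Omega_\rho(x)\Omega_\rho(x')$, with a total error $C_{L,\delta}\,\rho^\kappa$.

Let $Z$ be the finite vector with components $\log M_r(x)$ and $\log M_r(x')$, for $\rho\le r\le r_0$. Then $\Omega_\rho(x)\Omega_\rho(x')$ is a fixed bounded continuous function of $Z$. Let $\pi_{ab}$ be the law of $Z$ weighted by $M_a(x)M_b(x')$. Its Laplace transform is
$$\hat\pi_{ab}(\lambda)=\mathbb E\big[M_a(x)M_b(x')e^{\lambda\cdot Z}\big].$$
For $|\lambda|\le1$, Proposition 4.2(i) at scale $\rho$ and (3.9) give $\hat\pi_{ab}(\lambda)\le C_\rho$. If $\eta\le\rho^2/9$, two applications of Proposition 4.2(ii) then give
$$|\hat\pi_{ab}(\lambda)-\hat\pi_{\eta\eta}(\lambda)|\le C_\rho\big(\sqrt\eta+\theta_\eta(x)+\theta_\eta(x')\big).\tag{4.6}$$

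The measures whose Laplace transform is at most $C_\rho$ on the unit ball form a weakly compact set. On this set, the map to the transform on $|\lambda|\le1/2$, with the supremum norm, is continuous and injective. Its inverse is therefore uniformly continuous. It follows that the four numbers
$$\mathbb E[M_a(x)M_b(x')\Omega_\rho(x)\Omega_\rho(x')],\qquad a,b\in\{0,\eta\},$$
differ by a bounded function of the right-hand side of (4.6). This function tends to $0$ at $0$ and does not depend on the ensemble.

The four numbers enter $\mathbb E(S_0-S_\eta)^2$ with signs that sum to zero. Since $\int\theta_\eta\to0$ uniformly, their total contribution tends to $0$ with $\eta$, uniformly over all ensembles.

Altogether, the upper limit of the supremum in Theorem 2.1 is at most a constant times
$$L^{-1}+C_Lr_0^\kappa+\big(C\delta^\varepsilon+C_{L,\delta}\,\rho^\kappa\big)^{1/2}.$$
Let $\rho\to0$, $\delta\to0$, $r_0\to0$ and $L\to\infty$, in this order. ∎

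## 5 Proof of Proposition 4.1

### 5.1 Superharmonicity

**Lemma 5.1.** *Let $D=|u'|^2/(\operatorname{Im}u)^2+|v'|^2/(\operatorname{Im}v)^2$. In the upper half-plane,*
$$-\Delta W^{1/4}\ge\tfrac18W^{1/4}D.\tag{5.1}$$
*Furthermore, (4.2) holds, and*
$$m(x,r)\le C\sup_{|z-x-ir|<3r/4}\big(1-W(z)^{1/4}\big).\tag{5.2}$$

*Proof.* The function $\log|u-v|$ is harmonic, so (3.8) gives $\Delta\log W=-D$. Also,
$$2\partial\log W=\frac{u'}{i\operatorname{Im}u}\,\frac{\bar u-v}{u-v}+\frac{v'}{i\operatorname{Im}v}\,\frac{u-\bar v}{u-v}.$$
Since $|\bar u-v|\le|u-v|$, we get $|\nabla\log W|^2\le2D$. Hence
$$\Delta W^{1/4}=W^{1/4}\big(\tfrac14\Delta\log W+\tfrac1{16}|\nabla\log W|^2\big)\le-\tfrac18W^{1/4}D.$$

Thus $W^{1/4}$ is positive, superharmonic and at most $1$. The Riesz decomposition at the point $4i$ gives
$$\frac1{2\pi}\int\log\Big|\frac{z+4i}{z-4i}\Big|\;|\Delta W^{1/4}|\,dA\le1.$$
The logarithm is at least $c\operatorname{Im}z$ when $|\operatorname{Re}z|\le2$ and $\operatorname{Im}z\le2$. For fixed $z$, the set $\{(x,r):|z-x-ir|<r/2\}$ has measure at most $2\operatorname{Im}z$ with respect to $dx\,dr/r$. Fubini's theorem now gives (4.2).

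For (5.2), integrate $\Delta(1-W^{1/4})\ge0$ against a smooth cutoff and integrate by parts twice. ∎

### 5.2 A Local Trace Formula

For a Borel function $k:\mathbb R\to[0,1]$ and $\varphi\in C^2[0,1]$ with $\varphi(0)=\varphi(1)=0$, put
$$Y_\varphi(k)=\varphi(PkP)-P\varphi(k)P .$$
For any projection $P$ and bounded $\psi$, we have the identities
$$(PkP)^l-Pk^lP=\sum_{j=1}^{l-1}(Pk)^{l-j}[P,k^j]P,$$
$$[P,k^j]P\psi=\big([P,k^j\psi]-k^j[P,\psi]\big)P+[P,k^j][P,\psi].$$
They have the following consequence when $\varphi$ is a polynomial.

> **(W)** The operator $Y_\varphi(k)\psi$ is a finite linear combination, depending only on $\varphi$, of operators $w\,[P,k^j\psi]\,w'$. Here $j\ge0$, and $w,w'$ are words in $P$ and $k$.

Let $\beta(t)=-t\chi'(t)$. It is even and supported in $1\le|t|\le2$, and $\int_0^\infty\beta(t)\,dt/t=1$. Let $\Pi=1_{(-\infty,0)}$. For $T\in[0,1]$, define
$$\Psi_\varphi(T)=\frac1{2\pi}\int_{\mathbb R}\big(\varphi(\lambda)+\varphi(1-\lambda)\big)\,d\sigma,\qquad\text{where }\ \lambda(1-\lambda)=\frac T{4\cosh^2\pi\sigma}.$$
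This is a continuous function of $T$, and $\Psi_\varphi(0)=0$.

**Lemma 5.2.** *Let $\varphi$ be a polynomial with $\varphi(0)=\varphi(1)=0$, and let $\varepsilon>0$. There is $\delta\in(0,\frac12)$ with the following property. For every OPE with $m(0,1)\le\delta$, and every $k:\mathbb R\to[0,1]$ that equals $\Pi$ on $\{\delta\le|t|\le1/\delta\}$,*
$$\big|\operatorname{Tr}Y_\varphi(k)\beta-\Psi_\varphi(W(i))\big|\le\varepsilon.$$

*Proof.* Suppose not. Take counterexamples, indexed by $l$, with $\delta_l\to0$ and $W_l(i)\to T$. By (W), the trace is a fixed linear combination of terms
$$\operatorname{Tr}w\,[P_l,\psi],\qquad\psi\in\{\beta,\Pi\beta\},\tag{5.3}$$
where $w$ is a word in $P_l$ and $k_l$.

*The case $T=0$.* By (3.8), $W=\cosh^{-2}(\frac12\operatorname{dist}(u,\bar v))$ in the hyperbolic metric. By the Schwarz–Pick lemma, $W_l\to0$ at every point. Then (3.8), (3.10) and dominated convergence show that the terms (5.3) tend to $0=\Psi_\varphi(0)$. This is a contradiction.

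From now on, let $T>0$.

*Limits of the Weyl functions.* For $c>0$ and real $c'$, the identities of Lemma 3.1 and the function $D$ are unchanged under
$$(u,v,A_z,B_z)\mapsto\Big(\frac{u-c'}c,\ \frac{v-c'}c,\ \frac{A_z}{\sqrt c},\ \frac{B_z}{\sqrt c}\Big).$$
We may thus assume that $u_l(i)=i$. Since $T>0$, the points $v_l(i)$ stay in a compact subset of the lower half-plane. By Montel's theorem, $u_l$ and $v_l$ converge locally uniformly along a subsequence.

By (5.1) and $m(0,1)\le\delta_l$, the limits have zero derivative on a disc. They are therefore constants $u_0,v_0$ in the upper half-plane, and $\bar u_0,\bar v_0$ in the lower one. Moreover,
$$T=\frac{4\operatorname{Im}u_0\,|\operatorname{Im}v_0|}{|u_0-v_0|^2}.$$

*The model.* Choose orthogonal $e_1,e_2\in\mathbb C^2$ with $\pi|e_1|^2=\operatorname{Im}u_0$ and $\pi|e_2|^2=|\operatorname{Im}v_0|$. Put
$$e(c)=\frac{(c-v_0)e_1+(u_0-c)e_2}{u_0-v_0}.$$
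Then $e(u_0)=e_1$ and $e(v_0)=e_2$. Using $|u_0-v_0|^2=|\bar u_0-v_0|^2+4\operatorname{Im}u_0|\operatorname{Im}v_0|$, one checks that $e(\bar u_0)$ and $e(\bar v_0)$ are orthogonal, with norms $|e_1|$ and $|e_2|$. The projections $E_1$ and $E_2$ onto $e(u_0)$ and $e(\bar u_0)$ satisfy
$$\operatorname{Tr}E_1E_2=\frac{|\bar u_0-v_0|^2}{|u_0-v_0|^2}=1-T.$$

On $\mathcal H=L^2(\mathbb R;\mathbb C^2)$, with $u,v$ the limiting functions, set
$$A_z=\frac{e(u(z))}{t-z},\qquad B_z=\frac{e(v(z))}{t-z},\qquad P=E_1\otimes P_-+E_2\otimes P_+ .$$
Here $P_\pm$ project onto the Hardy spaces of the upper and lower half-planes. Then $PA_z=A_z$ and $PB_z=0$. Formula (3.5) holds by residues, and (3.7) holds because $e$ is affine. The vectors $A_z,B_z$ span a dense subspace, and this remains true if one value of $z$ is omitted.

*Convergence to the model.* For a finite linear combination $\zeta$ of the $A_z$ and $B_z$, let $\zeta_l$ be the same combination in the $l$-th ensemble. By (3.5), $\langle\zeta_l,\zeta_l'\rangle\to\langle\zeta,\zeta'\rangle$.

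Say that $\xi_l\in L^2(\mu_l)$ converges to $\xi\in\mathcal H$ if $\|\xi_l-\zeta_l\|\to\|\xi-\zeta\|$ for all $\zeta$. By density, this convergence respects linear combinations and inner products. Say that uniformly bounded operators $R_l$ converge to $R$ if $\xi_l\to\xi$ implies $R_l\xi_l\to R\xi$. It suffices to test this on $\zeta_l$ for a dense set of $\zeta$. Sums, products and uniform limits of convergent operator sequences converge.

Clearly $P_l\to P$, and each $G_w$ converges by (3.7). By the Stone–Weierstrass theorem, multiplication by any function in $C_0(\mathbb R)$ converges.

Next, $k_l\to\Pi$. To see this, take $\vartheta\in C_c(\mathbb R\setminus\{0\})$ with $0\le\vartheta\le1$. For large $l$, we have $k_l\vartheta=\Pi\vartheta\in C_0(\mathbb R)$. Moreover,
$$\|k_l(1-\vartheta)\xi_l\|\le\|(1-\vartheta)\xi_l\|\to\|(1-\vartheta)\xi\|,$$
and the right-hand side can be made arbitrarily small.

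So all words in $P_l$ and $k_l$ converge. Formula (3.6) passes to the limit, and it shows that $\operatorname{Tr}w[P_l,G_z]$ converges to its value in the model. These traces are bounded by $1/|\operatorname{Im}z|$. By (3.10), the terms (5.3) converge as well. Since $\varphi(\Pi)=0$, we conclude that
$$\operatorname{Tr}Y_\varphi(k_l)\beta\to\operatorname{Tr}\varphi(P\Pi P)\beta,$$
where the operator on the right is trace class by (W).

*The trace in the model.* We use the Mellin transform, as in Landau and Widom [21]. Split $L^2(\mathbb R)$ into the two half-lines, pass unitarily to the variable $\log|t|$, and take the Fourier transform, with dual variable $\sigma$.

The continuation of $t^{-1/2+i\sigma}$ through the upper half-plane equals $-ie^{-\pi\sigma}|t|^{-1/2+i\sigma}$ for $t<0$. So $P_+$ becomes multiplication by the projection onto the vector $(-ie^{-\pi\sigma},1)$. Consequently, on the range of $\Pi$, the operator $\Pi P\Pi$ becomes multiplication by
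$$(1-\ell)E_1+\ell E_2,\qquad\ell=(1+e^{2\pi\sigma})^{-1}.$$
This matrix has trace $1$ and determinant $T\ell(1-\ell)=T/(4\cosh^2\pi\sigma)$. Its eigenvalues are therefore the numbers $\lambda$ and $1-\lambda$ in the definition of $\Psi_\varphi$.

The symbols of $P\Pi P$ and $\Pi P\Pi$ have the same non-zero eigenvalues. Thus $\varphi(P\Pi P)$ is a convolution operator in $\log|t|$, whose symbol decays exponentially and has trace $\varphi(\lambda)+\varphi(1-\lambda)$. Integrating its continuous kernel along the diagonal against $\beta$ gives $\Psi_\varphi(T)$. This is the required contradiction. ∎

### 5.3 Proof of (4.1)

Write $k=k_{x,\eta}$. It is a sum of $O(1+\log(1/\eta))$ functions with bounded $\|\cdot\|_*$, one for each dyadic scale. By (3.9),
$$\operatorname{Var}(k)\le C\big(1+\log(1/\eta)\big).\tag{5.4}$$

Let $\varphi_s(\lambda)=\log(1+(e^s-1)\lambda)-s\lambda$. By (3.1),
$$\operatorname{Tr}Y_{\varphi_s}(k)=\Lambda\big(sk+\varphi_s(k)\big).$$
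The function $\varphi_s(k)$ is a sum of two functions with bounded $\|\cdot\|_*$, supported in $[-6,-4]$ and $[x-\eta,x+\eta]$. So (3.9) gives
$$\Lambda(sk)=\operatorname{Tr}Y_{\varphi_s}(k)+O(1).\tag{5.5}$$

Next, $\Psi_{\varphi_s}(T)=\Phi(s,T)$. Indeed, define $H$ by $\sinh H=\sqrt T\sinh(s/2)$. Then
$$\varphi_s(\lambda)+\varphi_s(1-\lambda)=\log\Big(1+\frac{\sinh^2H}{\cosh^2\pi\sigma}\Big).$$
The derivative of this expression in $H$ is $\tanh(\pi\sigma+H)-\tanh(\pi\sigma-H)$, whose integral over $\sigma$ is $4H/\pi$. Hence $\Psi_{\varphi_s}(T)=H^2/\pi^2$.

Given $\varepsilon_1>0$, choose a polynomial $\varphi$ that vanishes at $0$ and $1$ and satisfies $\|\varphi''-\varphi_s''\|_\infty\le\varepsilon_1$. Then $|\varphi-\varphi_s|\le\varepsilon_1\lambda(1-\lambda)$, so $|\Psi_\varphi-\Psi_{\varphi_s}|\le C\varepsilon_1$. We also have the inequality of Laptev and Safarov [22]:
$$|\operatorname{Tr}Y_{\varphi-\varphi_s}(k)|\le\tfrac12\varepsilon_1\operatorname{Var}(k).\tag{5.6}$$
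To verify it, take orthonormal eigenvectors $R_j$ of $PkP$ in the range of $P$, with eigenvalues $\lambda_j$. Expand $\varphi-\varphi_s$ to second order around $\lambda_j$, and use $\sum_j\|(k-\lambda_j)R_j\|^2=\|QkP\|_2^2$.

Finally, put $\beta_{x,r}(t)=\beta((t-x)/r)$ and use the partition of unity
$$1=\chi_{x,\eta}+\int_\eta^1\beta_{x,r}\,\frac{dr}r+(1-\chi_{x,1}).$$
Let $\psi$ be $\chi_{x,\eta}$, or $1-\chi_{x,1}$, or $\beta_{x,r}$ with $\eta\le r\le1$. For each fixed $j\ge0$, the function $k^j\psi$ differs by a constant from one with bounded $\|\cdot\|_*$. By (W) and Lemma 3.3, $\operatorname{Tr}Y_\varphi(k)\psi=O(1)$. In particular,
$$\operatorname{Tr}Y_\varphi(k)=\int_\eta^1\operatorname{Tr}Y_\varphi(k)\beta_{x,r}\,\frac{dr}r+O(1),$$
and the integrand is bounded.

Take $\delta$ from Lemma 5.2 for the accuracy $\varepsilon_1$. Apply that lemma after the change of variable $t\mapsto(t-x)/r$, under which $W$ and $m$ are invariant. If $\eta/\delta\le r\le\delta$ and $m(x,r)\le\delta$, the integrand is within $\varepsilon_1$ of $\Psi_\varphi(W(x+ir))$. The remaining values of $r$ have $dr/r$-measure at most
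$$2\log\frac1\delta+\frac1\delta\int_\eta^1m(x,r)\frac{dr}r .$$
Combining this with (5.4)–(5.6), and taking $\varepsilon_1$ small, proves (4.1). ∎

## 6 Proof of Proposition 4.2

Let $0\le a\le a'$ and $e=\gamma(g_{x,a}-g_{x,a'})$. This function is bounded by $|\gamma|$ and supported in $[x-a',x+a']$. By (3.4), $R_a-R_{a'}$ is an average of $\operatorname{Cov}_f(e,\psi)$ over tilts with $\|f\|_\infty\le2|\gamma|+B$.

We use the following consequence of (3.2). If $\ell=1$ wherever $e\ne0$, and $\ell=0$ wherever $\psi_2\ne0$, then
$$|\operatorname{Cov}_f(e,\psi_2)|\le\|e\|_\infty\|\psi_2\|_\infty\operatorname{Var}_f(\ell).\tag{6.1}$$

*Proof of (i).* Take $a'=r$, and write $\psi=\psi_1+\psi_2$ with $\psi_1=\psi\chi_{x,2r}$. Then $\|\psi_1\|_*\le CB$. Apply (3.9) to $\psi_1$. Apply (6.1) with $\ell=\chi_{x,r}$ to $\psi_2$, and bound $\operatorname{Var}_f(\ell)$ by (3.9).

*Proof of (ii).* Take $a=0$ and $a'=\eta$. Let $N=\lfloor\frac12\log_2(1/\eta)\rfloor$. For $1\le j\le N$, let $\rho_j=2^j\eta$, and let $y_j$ be a point of $\rho_j\mathbb Z$ nearest to $x$. Define
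$$\ell=\frac1N\sum_{j=1}^N\chi_{y_j,\rho_j},\qquad\theta_\eta(x)=\operatorname{Var}(\ell).$$
Then $\ell=1$ on $[x-\eta,x+\eta]$, and $\ell=0$ outside $[x-3\sqrt\eta,x+3\sqrt\eta]$.

Constants have zero covariance with every function. So write $\psi-\psi(x)=\psi_1+\psi_2$, where
$$\psi_1=(\psi-\psi(x))\,\chi_{x,3\sqrt\eta},\qquad\|\psi_1\|_*\le CB\sqrt\eta/r.$$
Now (3.9), (6.1) and Lemma 3.2 give the stated bound on $|R_0-R_\eta|$.

It remains to integrate $\theta_\eta$. Fix $i\le j$, and let $x$ range over an interval on which $y_j$ is constant. By (3.2) and (3.9), $\operatorname{Cov}(\,\cdot\,,\chi_{y_j,\rho_j})$ is integration against a fixed signed measure $\nu$ of total variation at most $C$. Hence
$$|\operatorname{Cov}(\chi_{y_i,\rho_i},\chi_{y_j,\rho_j})|\le|\nu|\big([x-3\rho_i,x+3\rho_i]\big).$$
The integral of the right-hand side over $x$ is at most $C\rho_i$. At most $C/\rho_j$ such intervals meet $[-1,1]$. Therefore
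$$\int_{-1}^1\theta_\eta\,dx\le\frac C{N^2}\sum_{i\le j}2^{i-j}\le\frac CN .\qquad∎$$

## 7 Proof of Theorems 2.2, 2.4, 1.1 and 1.2

We return to the general definition (2.2). Constants may now depend on the sequence of ensembles, but not on $n$.

*Proof of Theorem 2.2.* After an affine change of variable, assume that $\operatorname{supp}\phi\subset[-1,1]\subset U$. Fix a small $\eta$. By hypothesis, the finite-dimensional distributions of $h_{n,\eta}$ on $[-1,1]$ converge to those of $\mathsf h_\eta$.

For fixed $x$, the variance $\sigma_n^2$ of $h_{n,\eta}(x)$ is bounded. Otherwise, (3.3) and Lemma 3.2 would give $\log\mathbb Ee^{sh_{n,\eta}(x)/\sigma_n}\to s^2/2$ along a subsequence with $\sigma_n\to\infty$, which contradicts tightness. The same two facts now show that all exponential moments of $h_{n,\eta}(x)$ are bounded. Hence they converge.

We have $\|g_{x,\eta}-g_{x',\eta}\|_*\le C_\eta|x-x'|$. By (3.9) and Kolmogorov's criterion, $h_{n,\eta}$ is tight in $C[-1,1]$. Also by (3.9), the functions $\log\mathbb Ee^{\gamma h_{n,\eta}(x)}$ are equicontinuous in $x$.

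Thus $\int\phi M_\eta\,dx$ converges in distribution to the left-hand side of (2.3). Let $\eta\to0$, and use Theorem 2.1 and (2.3). ∎

*Proof of Corollary 2.3.* For $\psi\in C_c^\infty(0,\infty)$, we have $\int\psi h_{n,0}\,dx=X(F)$, where $F\in C_c^\infty(\mathbb R)$ and $F'=-\psi$ on $[0,\infty)$. Put $\tilde F(s)=F(s^2)$. By Plancherel's theorem,
$$\sigma_F^2=-\frac1{4\pi^2}\iint\log|s-t|\,\tilde F'(s)\tilde F'(t)\,ds\,dt .$$
Since $\tilde F'$ is odd, the substitution $x=s^2$, $y=t^2$ gives the stated covariance. ∎

*Proof of Theorem 2.4.* Again assume that $I=[-1,1]$. Write $h_{n,0}(x)=X(k_{x,1/n})+X(F_x)$, where
$$F_x=(f+g_{-5,1})+(g_{x,0}-g_{x,1/n}).$$
The first bracket equals $(g_{0,\eta}+f)-k_{0,\eta}$ for a fixed small $\eta$. Its variance is bounded, by the previous argument and (5.4). The variance of the second bracket is at most the expected number of particles in its support, which is bounded by (ii). Now (3.3), (3.4), (5.4), Lemma 3.2 and the Cauchy–Schwarz inequality give
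$$\log\mathbb Ee^{sh_{n,0}(x)}=\Lambda(sk_{x,1/n})+O\big(\sqrt{\log n}\big).$$

By (5.2), $m$ is bounded. By (i), $m(x,r)\to0$ uniformly for $n^{-1+\varepsilon}\le r\le n^{-\varepsilon}$. Since $\Phi(s,1)=s^2/(4\pi^2)$, Proposition 4.1 yields
$$\log\mathbb Ee^{sh_{n,0}(x)}=\Big(\frac{s^2}{4\pi^2}+o(1)\Big)\log n\tag{7.1}$$
for every real $s$, uniformly in $x\in I$.

For the upper bound, take $s=2\pi$ in (7.1). Then
$$\mathbb P\big(h_{n,0}(x)>(\pi^{-1}+\varepsilon)\log n\big)\le n^{-1-2\pi\varepsilon+o(1)}.$$
Take a union bound over a grid of mesh $1/n$. Between grid points, monotonicity of the count and (ii) cost only a constant.

For the lower bound, we use the chaos as in [9]. Let $0<\gamma'<\gamma<2\pi$ and $\kappa<(\gamma+\gamma')/(4\pi^2)$. Let $M_0$ and $M_0'$ correspond to $\gamma$ and $\gamma'$. On the event $\max_Ih_{n,0}\le\kappa\log n$, formula (7.1) gives, for some $c>0$ and all large $n$,
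$$\int_IM_0\,dx\le n^{-c}\int_IM_0'\,dx .$$
The right-hand side tends to $0$ in probability. The left-hand side converges in distribution to $\xi^\gamma(I)>0$. So the probability of the event tends to $0$. Now let $\gamma',\gamma\to2\pi$. The minimum is treated in the same way, with negative parameters. ∎

**Lemma 7.1.** *If $a_{n,n}\to\frac12$, $b_{n,n}\to0$ and (1.4) holds, then hypothesis (i) of Theorem 2.4 holds on compact subsets of $(-1,1)$.*

*Proof.* Let $z=x+iy$ and $F_{a,b}(\zeta)=z-b-a^2/\zeta$. Put $u_j=a_jp_j/p_{j-1}$, $v_j=a_jq_j/q_{j-1}$ and $w_j=a_j^2/v_j$. Both $u_j$ and $w_j$ lie in the upper half-plane, and (2.1) gives
$$u_{j+1}=F_{a_j,b_j}(u_j),\qquad w_j=F_{a_{j+1},b_j}(w_{j+1}).$$

Decrease the constant $c$ in (1.4), so that the parameters stay close to $(\frac12,0)$ for $|j-n|\le cn$. The fixed point $\zeta_*$ of $F_{a,b}$ in the upper half-plane then stays in a compact subset of it, and moves by $O(1/n)$ at each step.

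We measure the distance to it by
$$S=\frac{|\zeta-\zeta_*|}{\sqrt{\operatorname{Im}\zeta\,\operatorname{Im}\zeta_*}}=2\sinh\big(\tfrac12\operatorname{dist}(\zeta,\zeta_*)\big).$$
The map $F_{a,b}$ is a hyperbolic isometry followed by translation by $iy$. It therefore multiplies $S$ by at most $(1-y/\operatorname{Im}\zeta_*)^{1/2}$. By the triangle inequality, moving $\zeta_*$ changes $S$ to at most $(1+C/n)S+C/n$. For $y\ge n^{-1+\varepsilon}$ and large $n$, one full step thus changes $S$ to at most $(1-c'y)S+C/n$.

After the first two steps, we have $\operatorname{Im}\zeta\ge y$ and $|\zeta|\le C/y$, so $S\le Cy^{-3/2}$. Iterating from either end of the window to $j=n$, we get
$$S\le\frac C{ny}+Cy^{-3/2}e^{-c''ny}\to0 .$$
Hence $u_n-\zeta_*\to0$ and $w_n-\zeta_*\to0$. As $y\to0$, we have $|\zeta_*|\to\frac12$. Thus $v_n-\bar u_n\to0$, and $W\to1$ by (3.8). ∎

*Proof of Theorems 1.1 and 1.2.* Assume the convergence of the coefficients in Theorem 1.2. By [5, Corollary 2.2], for every real polynomial $F$,
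$$X(F)\to\mathcal N\Big(0,\sum_{k\ge1}k\hat F_k^2\Big),\qquad\hat F_k=\frac1\pi\int_0^\pi F(\cos\theta)\cos k\theta\,d\theta .\tag{7.2}$$

The measures $p_n^2\,d\mu_n$ and $p_{n-1}^2\,d\mu_n$ converge in moments to the arcsine law on $[-1,1]$. By (3.2) and the Christoffel–Darboux formula,
$$\limsup_{n\to\infty}\operatorname{Var}(F)\le\tfrac12\max_{[-1,1]}|F'|^2$$
whenever $F\in C^1(\mathbb R)$ and $F'$ grows at most polynomially. By polynomial approximation, (7.2) extends to such $F$.

Take $F(t)=\int_t^\infty\psi$, with $\psi\in C_c^\infty(-1,1)$. Then $X(F)=\int\psi h_n\,dx$. The variance in (7.2) equals $\iint\psi(x)\psi(y)\Sigma(x,y)\,dx\,dy$, because
$$\sum_{k\ge1}\frac{\sin k\theta\,\sin k\theta'}{\pi^2k}=\Sigma(\cos\theta,\cos\theta').$$

Theorem 2.2 now gives Theorem 1.2(a), and hence the first statement of Theorem 1.1. The last statement of Theorem 1.1 follows from the Denisov–Rakhmanov theorem [27, Theorem 1.4.2], which says that such measures have $a_n\to\frac12$ and $b_n\to0$. Theorem 1.2(b) follows from Theorem 2.4 and Lemma 7.1. ∎

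## 8 Examples

### 8.1 Jacobi Weights with a Continuous Factor

Let $d\mu=(1-x)^{\gamma_1}(1+x)^{\gamma_2}w(x)\,dx$ on $[-1,1]$, where $\gamma_1,\gamma_2>-1$ and $w$ is positive and merely continuous. Theorem 1.1 applies. We check that (1.5) holds as well.

The extremal property of $K(x,x)$ and comparison with the Jacobi weight give $K(x,x)\le Cn$ on compact subsets of $(-1,1)$. This is hypothesis (ii) of Theorem 2.4.

For (i), choose a positive polynomial $\tilde w$ with $\operatorname{osc}\log(w/\tilde w)\le\varepsilon$. Its recurrence coefficients are $\frac12+O(j^{-2})$ and $O(j^{-2})$ by [18, Theorem 1.10]. So Lemma 7.1 gives $\tilde W\to1$. Lemma 3.2 gives $W\ge e^{-\varepsilon}\tilde W$, and $\varepsilon$ is arbitrary.

### 8.2 Krawtchouk and Hahn Ensembles

Take the weight $\binom Nyp^y(1-p)^{N-y}$ at the points $y/n$, $y=0,\dots,N$, with $0<p<1$ and $N/n\to t>1$. Then
$$a_{j,n}=\frac{\sqrt{p(1-p)\,j(N-j+1)}}n,\qquad b_{j,n}=\frac{p(N-j)+(1-p)j}n .$$
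Condition (1.4) holds, and the lattice bounds the number of particles in an interval of length $1/n$. After an affine change of variable, both parts of Theorem 1.2 apply on the interval with endpoints
$$p(t-2)+1\pm2\sqrt{p(1-p)(t-1)}.$$

The same argument covers Hahn ensembles whose parameters grow linearly in $n$, with $N/n\to t>1$. In that case $a_{j,n}^2$ and $b_{j,n}$ are rational functions of $j/n$, $1/n$ and the rescaled parameters [17].

### 8.3 Hard and Soft Edges

Liu [23] proves the CLT with variance (2.4) for the rescaled points $\pm n^\alpha(x_j-x_0)$ at an edge $x_0$. Her or his examples include modified Jacobi weights and the hard edge of the Laguerre ensemble for $0<\alpha<2$, and soft edges with slowly varying coefficients for $0<\alpha<\frac23$. By Corollary 2.3, each of these CLTs implies convergence to the edge chaos for all $|\gamma|<2\pi$.

## Acknowledgements

Two ideas in Section 5 come from other settings. Rescaling Weyl functions to prove universality is due to Eichinger, Lukić and Simanek [10]. The model in Lemma 5.2 describes free fermions with a defect of transmission $T$, and its spectrum and counting statistics are known in the physics literature [11, 6].
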